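\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\SL}{\mathsf{SL}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
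\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Universality of scalar Cartan metrics and growth indicators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E40, 20F67, 20F65, 37D40}
\keywords{Anosov representations, scalar Cartan metrics, cubulated groups, Manhattan manifolds, growth indicators}

\begin{abstract}
We prove that every hyperbolic metric on a cubulated hyperbolic group that is invariant and quasi-isometric to a word metric is a limit of scalar Cartan metrics of Anosov representations. Word metrics are realized in a fixed dimension: for every finite generating set there is a representation into $\SL_d(\Z[q])$ whose degree in $q$ is the word length up to a bounded error, and which is Anosov for all large real $q$. Consequently, Manhattan manifolds of Anosov representations are dense among all Manhattan manifolds of the group. We also prove a converse to Quint's concavity theorem. Up to scale, every function that satisfies Quint's conditions on a cone avoiding the walls is the growth indicator of a Zariski dense transverse group.
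\end{abstract}

\maketitle

\section{Introduction}

Anosov representations, introduced by Labourie \cite{Lab} and Guichard--Wienhard \cite{GW}, are the higher rank counterpart of convex cocompact representations. Although the symmetric space is no longer negatively curved, Dey--Kapovich \cite{DK} showed that a suitable linear form applied to the Cartan projection gives a Gromov hyperbolic metric on the group. Reyes--Wang \cite{RW} call these \emph{scalar Cartan metrics} and prove their hyperbolicity for all relatively Morse groups. They also prove, as do Kim--Oh--Zimmer \cite{KOZ} independently, that Zariski dense relatively Anosov groups have $C^1$ Manhattan manifolds and strictly concave growth indicators. This paper treats the two inverse problems: which hyperbolic metrics arise in this way, and which functions are growth indicators?

Our setting is as follows. Let $\Gamma$ be a non-elementary hyperbolic group with a fixed symmetric word length $|\cdot|$. We write $\sigma_1\ge\sigma_2\ge\cdots$ for the singular values of a real matrix, $\norm{\cdot}=\sigma_1$ for its norm and $\lambda_1$ for its spectral radius. By \cite{KLP17,BPS}, a representation $\rho:\Gamma\to\SL_d(\R)$ is \emph{projective Anosov} if and only if there are $C,c>0$ with
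\[
\sigma_2(\rho(\gamma))\le Ce^{-c|\gamma|}\sigma_1(\rho(\gamma))\quad\text{for all }\gamma\in\Gamma.
\]
We say that $\Gamma$ is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Examples include free groups, surface groups, fundamental groups of closed hyperbolic $3$-manifolds, hyperbolic Coxeter groups and finitely presented $C'(1/6)$ groups, see \cite{BW,Wise}.

\subsection{Realization of word metrics}
Let $S\subset\Gamma$ be a finite set, not necessarily symmetric, that generates $\Gamma$ as a semigroup, and let $|\cdot|_S$ be its word length. Our main result says that this length can be read from a linear representation.

\begin{theoremalpha}\label{thm:A}
Let $\Gamma$ be a cubulated non-elementary hyperbolic group and let $S$ be as above. There are constants $d,C,q_0\ge2$ and a homomorphism $\rho:\Gamma\to\SL_d(\Z[q])$ such that, for every real number $q\ge q_0$, the specialization $\rho_q:\Gamma\to\SL_d(\R)$ is projective Anosov and
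\begin{equation}\label{eq:A}
\bigl|\log\norm{\rho_q(\gamma)}-|\gamma|_S\log q\bigr|\le C\,(|\gamma|_S+\log q)\quad\text{for all }\gamma\in\Gamma.
\end{equation}
In particular, the largest degree of an entry of $\rho(\gamma)$ differs from $|\gamma|_S$ by at most $C$.
\end{theoremalpha}

Applying \eqref{eq:A} to the powers of $\gamma$, we see that $\log\lambda_1(\rho_q(\gamma))/\log q$ equals the stable $S$-length of $\gamma$ up to a factor $1\pm C/\log q$. So the marked length spectrum of any Cayley graph of $\Gamma$ is reached by degenerating Anosov representations in a single character variety.

The closest earlier result is the theorem of Douba--Fl\'echelles--Weisman--Zhu \cite{DFWZ} that cubulated hyperbolic groups admit Anosov representations. They restrict reflection representations of right-angled Coxeter groups to quasiconvex subgroups, and the resulting metric is not prescribed. Our construction is different and does not use their theorem. The last assertion of Theorem~\ref{thm:A} has a precedent for braid groups, where Krammer \cite{Kra} recovers one particular word length from the degrees in a faithful representation.

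\subsection{Density of scalar Cartan metrics and Manhattan manifolds}
We call $\ell:\Gamma\to\R$ a \emph{hyperbolic length} if there is $C>0$ such that for all $g,h\in\Gamma$,
\begin{equation}\label{eq:length}
\begin{gathered}
\ell(g)\ge |g|/C-C,\qquad \ell(gh)\le\ell(g)+\ell(h)+C,\\
\ell(gh)\ge\ell(g)+\ell(h)-C\quad\text{whenever }|gh|=|g|+|h|.
\end{gathered}
\end{equation}
By the Morse lemma, any proper cobounded action on a roughly geodesic hyperbolic space gives a hyperbolic length. This covers all left-invariant hyperbolic metrics quasi-isometric to a word metric, and the orbit metrics of closed negatively curved manifolds. The function $\log\norm{\rho(\cdot)}$ of a projective Anosov representation is another example \cite{BPS,DK}. For cubulated groups, these last examples are dense.

\begin{theoremalpha}\label{thm:B}
Let $\ell$ be a hyperbolic length on a cubulated non-elementary hyperbolic group $\Gamma$. For every $\ep>0$ there are a projective Anosov representation $\rho:\Gamma\to\SL_d(\Z)$ and constants $c,C>0$ such that
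\[
(1-\ep)\ell(\gamma)-C\le c\log\norm{\rho(\gamma)}\le(1+\ep)\ell(\gamma)+C\quad\text{for all }\gamma\in\Gamma.
\]
\end{theoremalpha}

If $\ell$ is symmetric, the same bounds hold for the scalar Cartan metric given by $\frac c2\log(\sigma_1/\sigma_d)(\rho(\gamma))$. Hence scalar Cartan metrics are dense in the space of metric structures on $\Gamma$ of Furman \cite{Fur} and Oreg\'on-Reyes \cite{OR}. In a related direction, Brody--Reyes \cite{BR} approximate the hyperbolic metrics of certain real hyperbolic lattices by cubulations.

For hyperbolic lengths $\ell_0,\dots,\ell_m$ and $\vv\in\R^m$, let $\Theta(\vv)$ be the critical exponent of
\[
s\mapsto\sum_{\gamma\in\Gamma}e^{-\sum_{j=1}^m v_j\ell_j(\gamma)-s\ell_0(\gamma)}.
\]
The graph of $\Theta$ is the \emph{Manhattan manifold} of the tuple \cite{CRS,RW}.

\begin{corollaryalpha}\label{cor:C}
Let $\Gamma$ be as in Theorem~\ref{thm:B}. The function $\Theta$ of any tuple of hyperbolic lengths is a locally uniform limit of the corresponding functions of tuples $(c_j\log\norm{\rho_j(\cdot)})_{j=0}^m$, with $c_j>0$ and $\rho_j$ projective Anosov.
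\end{corollaryalpha}

\begin{remark}
Some hypothesis on $\Gamma$ is needed. For a uniform lattice in $\mathsf{Sp}(n,1)$ with $n\ge2$, superrigidity \cite{Cor} makes $\log\lambda_1\circ\rho$ proportional to the Riemannian translation length for every $\rho$, so Theorem~\ref{thm:B} fails. We do not prove a version of Theorems~\ref{thm:A} and~\ref{thm:B} with peripheral subgroups.
\end{remark}

\subsection{A converse to Quint's theorem}
Let $\G$ be a connected semisimple real algebraic group without compact factors, with Cartan projection $\mu:\G\to\fa^+$ and opposition involution $\iota$. Call a pair $(\Lc,\psi)$ \emph{admissible} if
\begin{itemize}
\item $\Lc\subset\fa^+$ is a closed convex $\iota$-invariant cone with non-empty interior;
\item $\psi:\Lc\to[0,\infty)$ is homogeneous of degree one, concave, upper semicontinuous, $\iota$-invariant, and positive on the interior of $\Lc$.
\end{itemize}
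By Benoist \cite{Ben} and Quint \cite{Qui}, the limit cone and the growth indicator of a Zariski dense discrete subgroup form an admissible pair. Away from the walls, there is no other restriction on their shape.

\begin{theoremalpha}\label{thm:D}
Let $(\Lc,\psi)$ be admissible, with $\Lc\setminus\{0\}$ contained in the interior of $\fa^+$. For every sufficiently small $t>0$ there is a Zariski dense, Borel transverse, free subgroup of $\G$ whose limit cone is $\Lc$ and whose growth indicator is $t\psi$.
\end{theoremalpha}

In rank at least two we may take $\psi$ piecewise linear and not linear. The growth indicator is then neither strictly concave nor differentiable. So the regularity theorems of \cite{RW,KOZ} cannot extend to transverse groups without a further hypothesis. The groups we construct are infinitely generated.

The realization of limit cones alone is due to Benoist \cite{Ben}. Related results were obtained by Kucherenko--Quas \cite{KQ} for pressure functions, and by Coulon--Louvaris--Wise--Yehuda \cite{CLWY} for growth rates of subgroups of hyperbolic groups.

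\subsection{Comments on the proofs}
To prove Theorem~\ref{thm:A} we attach a unipotent matrix to each halfspace of the cube complex, in such a way that crossing hyperplanes receive commuting matrices. Multiplying along paths gives a representation, as in the map of Haglund--Wise \cite{HW} to a right-angled Artin group. Our matrices couple only hyperplanes that are far apart. By separability of double cosets, the product along a geodesic of bounded length is then, apart from a small error, a sum of positive terms indexed by chains of nested halfspaces.

We choose the degree of each term by a minimum formula, so that the largest degree is the $S$-length. The finitely many labels in this formula play the role of Cannon's tails \cite{Can}. The main difficulty is the singular value gap, since two families of chains could run side by side without communicating. We lower by one the degree of each step that is close to violating the geometric constraints. Every chain of nearly maximal degree can then be rerouted through one fixed state. This makes the product comparable to a positive matrix of rank one, and Birkhoff's contraction theorem gives the gap.

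For Theorem~\ref{thm:D} we work inside a Schottky group and steer long words so that all their subwords point in a prescribed direction. Cancellation then shortens a word without changing its direction.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} collects the facts we quote. Section~\ref{sec:framework} proves a framework theorem on products of almost positive matrices, and Section~\ref{sec:chains} constructs the weighted chains. We combine the two in Section~\ref{sec:word} to prove Theorem~\ref{thm:A}. Theorem~\ref{thm:B} and Corollary~\ref{cor:C} are deduced in Section~\ref{sec:density}. Section~\ref{sec:growth}, which is independent of Sections~\ref{sec:framework}--\ref{sec:density}, proves Theorem~\ref{thm:D}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hyperbolic cube complexes}
Until the end of Section~\ref{sec:density}, the hyperbolic group $\Gamma$ acts properly and cocompactly on a CAT(0) cube complex $X$. After one cubical subdivision, no element of $\Gamma$ exchanges the two sides of a hyperplane. We work in the $1$-skeleton with its path metric $\dd$. This is a locally finite graph whose geodesic triangles are $\delta$-slim for some integer $\delta\ge1$.

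A hyperplane $W$ divides the vertices into two \emph{halfspaces} $h$ and $h^*$. Its \emph{carrier} $\Nc(W)$ is the set of endpoints of the edges dual to $W$. We write $\dd(W,W')$ for the distance between two carriers. The following facts are standard \cite{Sag,Wise}.
\begin{itemize}
\item An edge path is geodesic if and only if it crosses no hyperplane twice. Two edge paths with the same endpoints differ by backtracks and by moves across squares.
\item Halfspaces and carriers are convex. The distance from a vertex to a convex set is the number of hyperplanes separating them.
\item The stabilizer of $W$ acts cocompactly on $\Nc(W)$, so it is quasiconvex.
\end{itemize}

\begin{lemma}\label{lem:nested}
Suppose a geodesic crosses $W$ and later $W'$, entering the halfspaces $h$ and $h'$, and that $\dd(W,W')>0$. Then $h\supset h'$, and this is the only inclusion of a halfspace of $W'$ in a halfspace of $W$.
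\end{lemma}

\begin{proof}
The geodesic meets $h^*\cap h'^*$, $h\cap h'^*$ and $h\cap h'$, so it suffices to show that $h^*\cap h'$ is empty. Otherwise the convex set $h'$ contains an edge dual to $W$. The convex set $\Nc(W)$ then meets both $h'$ and $h'^*$, so it contains an edge dual to $W'$. This contradicts $\dd(W,W')>0$.
\end{proof}

\subsection{Separability}
By Agol \cite{Agol} and Haglund--Wise \cite{HW}, every quasiconvex subgroup of $\Gamma$ is closed in the profinite topology. In particular $\Gamma$ is residually finite. Minasyan \cite{Min} proved that in a hyperbolic group with this property, every product of finitely many quasiconvex subgroups is closed. Hence all double cosets of quasiconvex subgroups of $\Gamma$ are closed.

\begin{lemma}\label{lem:covers}
For every $M>0$ there are finite index normal subgroups $\Gamma_2\subset\Gamma_1$ of $\Gamma$ with the following properties.
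\begin{enumerate}
\item Every non-trivial element of $\Gamma_1$ moves every vertex by more than $10M$.
\item If $g\in\Gamma_2$, $\dd(W,W')\le M$ and $\dd(W,gW')\le M$, then some $g_1\in\Gamma_1$ satisfies $g_1W=W$ and $g_1W'=gW'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition (1) excludes finitely many conjugacy classes, so $\Gamma_1$ exists by residual finiteness. Let $\Gamma_W$ be the stabilizer of $W$ in $\Gamma_1$. There are finitely many $\Gamma$-orbits of pairs $(W,W')$ with $\dd(W,W')\le M$. For a representative of each orbit, the set $\{g\in\Gamma:\dd(W,gW')\le M\}$ is a finite union of double cosets $\Gamma_Wg\Gamma_{W'}$, by cocompactness on the carriers. Choose $\Gamma_2$ disjoint from those of these closed double cosets that do not contain $1$. An element $g$ as in (2) then equals $g_1g_2$ with $g_1\in\Gamma_W$ and $g_2\in\Gamma_{W'}$. This proves (2) for the representatives, and normality gives it for all pairs.
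\end{proof}

\subsection{Growth indicators and Schottky groups}\label{sec:schottky}
Let $\G$ be as in the introduction, and give $\fa$ the norm induced by the Killing form. We have $\mu(g^{-1})=\iota\mu(g)$, and $\iota$ is an isometry. The \emph{limit cone} of a discrete subgroup $\Gamma'<\G$ is the asymptotic cone of $\mu(\Gamma')$. Its \emph{growth indicator} is the upper semicontinuous function
\[
\psi_{\Gamma'}(u)=\norm u\,\inf_{\Cc\ni u}\ \limsup_{T\to\infty}\frac1T\log\#\{\gamma\in\Gamma':\mu(\gamma)\in\Cc,\ \norm{\mu(\gamma)}\le T\},
\]
where $\Cc$ ranges over open cones, and $\psi_{\Gamma'}(0)=0$. The group is \emph{Borel transverse} if every simple root tends to infinity along $\mu(\Gamma')$ and distinct limit flags are transverse. Subgroups of Borel Anosov groups have this property.

We use the following form of the ping-pong lemma \cite{Ben,KLP14}. If the attracting and repelling flags of finitely many loxodromic elements are pairwise transverse, then sufficiently high powers of them freely generate a Borel Anosov group. Moreover, there is $C>0$ such that
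\begin{equation}\label{eq:additive}
\norm{\mu(gg')-\mu(g)-\mu(g')}\le C
\end{equation}
whenever the concatenation $gg'$ is a reduced word in these generators.

\section{A framework theorem for singular value gaps}\label{sec:framework}

Inequalities between vectors or matrices are meant entrywise, and vectors carry the Euclidean norm.

\begin{theorem}\label{thm:framework}
Let $0<\eta\le1/100$. Let $B_k=P_k+E_k$, for $1\le k\le m$, be real square matrices of the same size, and let $r_1,\dots,r_{m+1}$ and $c_0,\dots,c_m$ be non-negative vectors of norm at most $1$. Assume that
\begin{enumerate}
\item $\eta\,r_kc_k^\top\le P_k\le r_kc_k^\top$ for $1\le k\le m$;
\item $\langle c_k,r_{k+1}\rangle\ge\eta$ for $0\le k\le m$;
\item $\norm{E_k}\le\eta^7$ for $1\le k\le m$.
\end{enumerate}
Then $B=B_1\cdots B_m$ and $P=P_1\cdots P_m$ satisfy
\[
2^{-m}\eta^4\norm P\le\norm B\le2^m\eta^{-7}\norm P\qquad\text{and}\qquad\sigma_2(B)\le C_\eta\tau^m\sigma_1(B),
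\]
where $C_\eta>0$ and $\tau<1$ depend only on $\eta$.
\end{theorem}

\begin{proof}
Write $v=v^+-v^-$ for the decomposition of a vector into its positive and negative parts. Consider the closed convex cones
\[
\Cc_k=\Bigl\{v:\ \norm{v^-}\le\tfrac\eta4\langle c_k,v\rangle,\ \ \norm v\le\eta^{-3}\langle c_k,v\rangle\Bigr\},
\]
none of which contains a line. Let $k\ge1$ and $v\in\Cc_k$ with $\langle c_k,v\rangle=1$. Then $\langle c_k,v^-\rangle\le\eta/4$ and $1\le\langle c_k,v^+\rangle\le2$, so
\begin{equation}\label{eq:cone}
\tfrac\eta2r_k\le P_kv\le2r_k\qquad\text{and}\qquad\norm{E_kv}\le\eta^4.
\end{equation}
Any $u$ within distance $\eta^4$ of $B_kv$ therefore satisfies
\[
\norm{u^-}\le2\eta^4,\qquad\norm u\le3,\qquad\langle c_{k-1},u\rangle\ge\eta^2/2-2\eta^4\ge\eta^2/3,
\]
and so lies in $\Cc_{k-1}$. The same three bounds show that $\Cc_m$ contains the closed ball $\mathcal U$ of radius $\eta^4$ about $r=r_{m+1}$.

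\medskip\noindent\textbf{The gap.}
For $v,v'\in\Cc_k$ normalized as above we have $B_kv-\frac{\eta^4}3B_kv'\in\Cc_{k-1}$. Thus $B_k\Cc_k$ has diameter at most $D_\eta=2\log(3\eta^{-4})$ in the Hilbert projective metric of $\Cc_{k-1}$. By Birkhoff's theorem \cite{Bir}, the map $B_k:\Cc_k\to\Cc_{k-1}$ contracts these metrics by the factor $\tau=\tanh(D_\eta/4)$. So $B\Cc_m$ has diameter at most $\ep=D_\eta\tau^{m-1}$ in $\Cc_0$.

If $u,u'\in B\Cc_m$ and $\langle c_0,u\rangle=\langle c_0,u'\rangle=1$, then $e^\ep u-u'\in\Cc_0$, whence $\norm{e^\ep u-u'}\le\eta^{-3}(e^\ep-1)$. As $\norm{u'}\ge1$, this bounds the sine of the angle between $u$ and $u'$. It follows that
\[
\norm{Bv\wedge Bv'}\le4\eta^{-3}(e^\ep-1)\sigma_1(B)^2\quad\text{for all }v,v'\in\mathcal U.
\]
For unit vectors $z,z'$, put $v=r+\eta^4z$ and $v'=r+\eta^4z'$. Then $\eta^8z\wedge z'=v\wedge v'-v\wedge r-r\wedge v'$. Hence $\sigma_1(B)\sigma_2(B)\le12\eta^{-11}(e^\ep-1)\sigma_1(B)^2$, which gives the gap.

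\medskip\noindent\textbf{The norm.}
Let $v_m=r$ and $v_{k-1}=B_kv_k\in\Cc_{k-1}$. Put $P_0=c_0^\top$ and let $r_0$ be the scalar $1$, so that (1) also holds for $k=0$. By \eqref{eq:cone},
\[
P_{k-1}P_kv_k\ge\tfrac{\eta^3}2\langle c_k,v_k\rangle r_{k-1}\qquad\text{and}\qquad|P_{k-1}E_kv_k|\le\eta^4\langle c_k,v_k\rangle r_{k-1}.
\]
Therefore $\frac12P_{k-1}P_kv_k\le P_{k-1}v_{k-1}\le2P_{k-1}P_kv_k$. Multiplying on the left by $P_0\cdots P_{k-2}\ge0$ and iterating, we find that $\langle c_0,v_0\rangle$ and $c_0^\top Pr$ agree up to a factor $2^m$.

By (1) we have $\eta^2a\,r_1c_m^\top\le P\le a\,r_1c_m^\top$, where $a=c_1^\top P_2\cdots P_{m-1}r_m$ if $m\ge2$ and $a=1$ if $m=1$. So $\eta^4\norm P\le\eta^4a\le c_0^\top Pr\le\norm P$.

Finally, $\langle c_0,v_0\rangle\le\norm B$. For a unit vector $z$, both vectors $v_0\pm\eta^4Bz$ lie in $\Cc_0$. Adding the bounds on their norms gives $\norm{Bz}\le\eta^{-7}\langle c_0,v_0\rangle$. These comparisons together prove the estimate for $\norm B$.
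\end{proof}

\section{Weighted chains of hyperplanes}\label{sec:chains}

\subsection{Contact intervals}
Let $\bx=(x_0,\dots,x_n)$ be a geodesic in $X$. For $1\le i\le n$, let $e_i$ be the oriented edge from $x_{i-1}$ to $x_i$, let $W_i$ be its dual hyperplane, and let $h_i$ be the halfspace it enters. A hyperplane separating $x_t$ from $\Nc(W_i)$ is crossed between $x_i$ and $x_t$, and nowhere else. So $\dd(x_t,\Nc(W_i))$ does not decrease as $t$ moves away from $i$, and
\[
\{t:\dd(x_t,\Nc(W_i))\le2\delta\}=[a_i,b_i]
\]
is an interval of integers containing $i$. Let $\nu$ bound the number of carriers within distance $2\delta$ of a vertex. We call the index $i$ \emph{transverse} if $[a_i,b_i]\subset[i-2\nu,i+2\nu]$. Put $\kappa_0=10\delta+4$.

\begin{lemma}\label{lem:contact}
\begin{enumerate}
\item Among any $2\nu+1$ consecutive indices, one is transverse.
\item Let $i<j$ with $a_j-b_i\ge2$, which holds whenever $\dd(W_i,W_j)>4\delta+1$. Then $\dd(W_i,W_j)\ge a_j-b_i-\kappa_0$, and all $p\in\Nc(W_i)$ and $p'\in\Nc(W_j)$ satisfy
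\[
\bigl|\dd(p,p')-\dd(W_i,W_j)-\dd(p,x_{b_i})-\dd(p',x_{a_j})\bigr|\le\kappa_0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $i\in[t,t+2\nu]$ is not transverse, then $[a_i,b_i]$ contains $t$ or $t+2\nu$. This happens for at most $2\nu$ indices, which proves (1).

For $t\in[a_i,b_i]$ and $t'\in[a_j,b_j]$ we have $\dd(W_i,W_j)\le|t-t'|+4\delta$. This gives the sufficient condition in (2). Now assume $a_j-b_i\ge2$. The vertices $z=x_{b_i+1}$ and $z'=x_{a_j-1}$ are more than $2\delta$ away from both carriers, and the carriers are convex. The quadrilateral with vertices $p,x_i,x_j,p'$ thus shows that $z$ is within $2\delta$ of $[p,p']$. The triangle with vertices $z,x_j,p'$ shows that $z'$ is within $\delta$ of $[z,p']$. Hence $\dd(p,p')\ge\dd(p,z)+\dd(z,z')+\dd(z',p')-6\delta$, and so
\[
0\le\dd(p,x_{b_i})+(a_j-b_i)+\dd(p',x_{a_j})-\dd(p,p')\le6\delta+4.
\]
In particular $-6\delta-4\le\dd(W_i,W_j)-(a_j-b_i)\le4\delta$. The last two estimates give (2).
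\end{proof}

\subsection{States, arrows and weights}
Fix a vertex $o$ and put $\kappa=4\nu+\kappa_0$ and $R=4\kappa$. Choose $\Lambda\ge1$ such that
\[
\dd(o,go)\le\Lambda|g|_S\qquad\text{and}\qquad|g|_S\le\Lambda\dd(o,go)+\Lambda\qquad\text{for all }g\in\Gamma.
\]
An \emph{$S$-geodesic} to $\gamma$ is the sequence of prefixes of a shortest $S$-word for $\gamma$. By the Morse lemma there is $H$ such that its image under $g\mapsto go$ is within Hausdorff distance $H$ of every geodesic from $o$ to $\gamma o$. We also require every vertex to be within $H$ of $\Gamma o$. For a vertex $x$, let
\[
\Bc(x)=\{g\in\Gamma:\dd(go,x)\le R+H\}.
\]
Let $D$ be an integer bounding $|g^{-1}g'|_S$ for all $x$ and all $g,g'\in\Bc(x)$. Finally, fix an integer $L\ge10(R+H)+\Lambda(D+1)$.

\begin{definition}
A \emph{state} is a pair $\omega=(e,\beta)$, where $e$ is an oriented edge with terminal vertex $x(\omega)$, and $\beta:\Bc(x(\omega))\to\{0,\dots,D\}$ is any function. We write $W(\omega)$ for the hyperplane dual to $e$ and $h(\omega)$ for the halfspace that $e$ enters. The \emph{defect} of a pair of states is $\dd(x(\omega),x(\omega'))-\dd(W(\omega),W(\omega'))$.

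There is an \emph{arrow} $\omega\to\omega'$ if the defect is at most $3\kappa$ and
\[
h(\omega)\supset h(\omega'),\qquad L\le\dd(x(\omega),x(\omega'))\le4L.
\]
The arrow is \emph{tight} if the defect is at most $\kappa$, and \emph{slack} otherwise. The \emph{weight} $w(\omega,\omega')$ of a tight arrow from $(e,\beta)$ to $(e',\beta')$ is
\begin{equation}\label{eq:weight}
\min\bigl\{\beta(g)+|g^{-1}g'|_S-\beta'(g'):\ g\in\Bc(x(\omega)),\ g'\in\Bc(x(\omega'))\bigr\}.
\end{equation}
The weight of a slack arrow is this minimum minus $1$.
\end{definition}

The group $\Gamma$ acts on states and on arrows with finitely many orbits, and it preserves weights. Weights are non-negative integers, since $|g^{-1}g'|_S\ge D+1$ in \eqref{eq:weight}. The two hyperplanes of an arrow are at distance at least $L-3\kappa>4\delta+1$.

A \emph{chain along $\bx$} is a sequence $\fc=(\omega_1\to\cdots\to\omega_l)$ with $l\ge2$ and $W(\omega_j)=W_{i_j}$ for some \emph{indices} $i_1<\dots<i_l$. Its weight $w(\fc)$ is the sum of the weights of its arrows. Lemma~\ref{lem:nested} gives $h(\omega_j)=h_{i_j}$ for all $j$. Since $3\kappa+\kappa_0\le R$, Lemma~\ref{lem:contact} gives, for $j<l$,
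\begin{equation}\label{eq:local}
i_j\le b_{i_j}<a_{i_{j+1}}\le i_{j+1},\qquad\dd(x(\omega_j),x_{b_{i_j}})\le R,\qquad\dd(x(\omega_{j+1}),x_{a_{i_{j+1}}})\le R.
\end{equation}

\subsection{Chains detect the word length}
From now on $\bx$ joins $o$ to $\gamma o$. Define
\[
F(x)=\min\{|g|_S:g\in\Bc(x)\}\qquad\text{and}\qquad f(t)=F(x_t).
\]
Then $0\le|g|_S-F(x)\le D$ for $g\in\Bc(x)$. In particular $f(0)=0$ and $|f(n)-|\gamma|_S|\le D$. For a transverse index $i$, the \emph{standard state} $\zeta_i$ is the edge $e_i$ with the function $g\mapsto|g|_S-f(i)$. The \emph{loss} of a chain $\fc$ from $\omega_1$ to $\omega_l$ is
\[
F(x(\omega_l))-F(x(\omega_1))-w(\fc).
\]
It is additive under concatenation.

\begin{lemma}\label{lem:loss}
The following hold for chains along $\bx$.
\begin{enumerate}
\item A chain with $k$ slack arrows has loss at least $k-2D$.
\item A single arrow has loss at most $2D+1$.
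\item If $i,j$ are transverse and $j-i\ge L$, there is a chain of standard states from $\zeta_i$ to $\zeta_j$ with loss at most $0$.
\item Let $\omega\to\omega'$ be a tight arrow with indices $i<j$. Then $\omega\to\zeta_t$ for every transverse $t\in[b_i+2L,b_i+3L]$, and $\zeta_t\to\omega'$ for every transverse $t\in[a_j-3L,a_j-2L]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix an $S$-geodesic to $\gamma$. By \eqref{eq:local} it has an element $g_j$ in each $\Bc(x(\omega_j))$. We claim that $g_j$ precedes $g_{j+1}$. Otherwise $g_{j+1}o$ is within $H$ of a geodesic from $o$ to $g_jo$, so $\dd(o,g_{j+1}o)\le\dd(o,g_jo)+H$. By \eqref{eq:local} this gives $a_{i_{j+1}}-b_{i_j}\le4R+3H$. Then $L\le6R+3H$, which is false.

Thus $|g_j^{-1}g_{j+1}|_S=|g_{j+1}|_S-|g_j|_S$. Write $\beta_j$ for the function of $\omega_j$. Using the pairs $(g_j,g_{j+1})$ in \eqref{eq:weight} and summing, we get
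\[
w(\fc)+k\le\beta_1(g_1)+|g_l|_S-|g_1|_S-\beta_l(g_l)\le F(x(\omega_l))-F(x(\omega_1))+2D.
\]

(2) In \eqref{eq:weight} we have $|g^{-1}g'|_S\ge|g'|_S-|g|_S\ge F(x(\omega'))-F(x(\omega))-D$ and $\beta(g)-\beta'(g')\ge-D$.

(3) Suppose first that $j-i\le4L$. As $a_j-b_i\ge L-4\nu>\kappa_0$, Lemmas~\ref{lem:contact} and~\ref{lem:nested} show that $h_i\supset h_j$ and that the defect of $(\zeta_i,\zeta_j)$ is at most $4\nu+\kappa_0=\kappa$. So $\zeta_i\to\zeta_j$ is a tight arrow. Its weight is at least $f(j)-f(i)$, because $|g|_S+|g^{-1}g'|_S\ge|g'|_S$. If $j-i>4L$, step to a transverse index in $[i+L,i+2L]$ and repeat.

(4) By Lemma~\ref{lem:contact}, tightness gives $\dd(x(\omega),x_{b_i})\le\kappa+\kappa_0\le R$. So $\dd(x(\omega),x_t)\in[L,4L]$. Since $a_t-b_i>\kappa_0$, we get as in (3) that $h_i\supset h_t$ and that the defect of $(\omega,\zeta_t)$ is at most $(\kappa+\kappa_0)+2\nu+\kappa_0\le3\kappa$. The second assertion is symmetric.
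\end{proof}

There is an integer $C_0$, independent of $\gamma$ and $\bx$, that bounds all weights and satisfies
\begin{equation}\label{eq:C0}
|F(x)-F(y)|\le C_0\ \text{ if }\dd(x,y)\le L,\qquad f(t')-f(t)\ge\frac{t'-t}\Lambda-C_0\ \text{ if }t\le t'.
\end{equation}
Only the second estimate, for $t'-t\ge L$, needs an argument. Choose $g\in\Bc(x_t)$ and $g'\in\Bc(x_{t'})$ on an $S$-geodesic to $\gamma$. As in the proof of (1), $g$ precedes $g'$. So $|g'|_S-|g|_S=|g^{-1}g'|_S\ge(t'-t-2R-2H)/\Lambda$, as required.

Put $C_1=4C_0+2D$. Combining Lemma~\ref{lem:loss}(1) with \eqref{eq:local} and \eqref{eq:C0}, a chain $\fc$ with $k$ slack arrows and with indices in $[s,u]\subset[0,n]$ satisfies
\begin{equation}\label{eq:upper}
w(\fc)\le f(u)-f(s)+C_1-k-\frac{(b_{i_1}-s)+(u-a_{i_l})}\Lambda\le f(u)-f(s)+C_1.
\end{equation}

\section{Realization of word metrics}\label{sec:word}

We fix the remaining constants in the following order:
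\begin{gather*}
C_2=C_1+C_0+6D+3,\qquad U=14C_2,\qquad U'=U+C_1,\\
Q=(\Lambda+4L)U'+2R,\qquad N=\lceil4Q\rceil+100L,\qquad M=4N.
\end{gather*}
Let $\Gamma_2\subset\Gamma_1$ be given by Lemma~\ref{lem:covers} for this $M$.

\subsection{The representation}
The \emph{class} of a state $\omega$ is the pair of orbits
\[
[\omega]=(\Gamma_1\omega,\ \Gamma_2W(\omega)).
\]
The set $\Sigma$ of classes is finite. Let $(\one_\alpha)_{\alpha\in\Sigma}$ be the standard basis of $\R^\Sigma$. By normality $\Gamma$ acts on $\Sigma$, and we write $\pi(\gamma)$ for the corresponding permutation matrix. A class \emph{lies on} $W$ if its second coordinate is $\Gamma_2W$. Equivalently, it is the class of a state with hyperplane $W$.

Define a matrix $K$ indexed by $\Sigma$ by setting $K([\omega],[\omega'])=q^{w(\omega,\omega')}$ for every arrow $\omega\to\omega'$, all other entries being $0$. This is consistent. Indeed, if $g\omega\to g'\omega'$ is also an arrow with $g,g'\in\Gamma_1$, then $g^{-1}g'$ moves $x(\omega')$ by at most $8L$, so $g=g'$.

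For a halfspace $h$, let $J_h$ be the diagonal matrix whose entry at $[\omega]$ is $1$ if $h(\omega)=h$ and $-1$ if $h(\omega)=h^*$. Its entry is $0$ at the classes that do not lie on the hyperplane of $h$. This is consistent because no element of $\Gamma$ exchanges $h$ and $h^*$. For a chain $\fc$ from $\omega_1$ to $\omega_l$, put
\[
Z(\fc)=q^{w(\fc)}\one_{[\omega_1]}\one_{[\omega_l]}^\top.
\]

\begin{lemma}\label{lem:lift}
\begin{enumerate}
\item Suppose that $\alpha$ lies on $W$, that $\alpha'$ lies on $W'$, that $\dd(W,W')\le M$ and that $K(\alpha,\alpha')\ne0$. Then there is an arrow with classes $\alpha,\alpha'$ and hyperplanes $W,W'$.
\item Let $i_1<\dots<i_l$ be indices of $\bx$ with $l\ge2$ and $i_{j+1}-i_j\le M$. Taking classes is a bijection from the chains with these indices onto the sequences $(\alpha_1,\dots,\alpha_l)$ in which $\alpha_j$ lies on $W_{i_j}$ and $K(\alpha_j,\alpha_{j+1})\ne0$. Moreover, summing over these chains,
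\[
J_{h_{i_1}}KJ_{h_{i_2}}K\cdots KJ_{h_{i_l}}=\sum_\fc Z(\fc).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take an arrow $\omega\to\omega'$ with classes $\alpha,\alpha'$. After translating it by an element of $\Gamma_2$, we have $W(\omega)=W$, and $W'=gW(\omega')$ for some $g\in\Gamma_2$. Since $\dd(W,W(\omega'))\le4L\le M$, Lemma~\ref{lem:covers}(2) gives $g_1\in\Gamma_1$ with $g_1W=W$ and $g_1W(\omega')=W'$. The arrow $g_1\omega\to g_1\omega'$ has the required hyperplanes, and hence also the required classes.

(2) Given $(\alpha_j)$, part (1) provides arrows $\omega_j\to\omega'_{j+1}$ with classes $\alpha_j,\alpha_{j+1}$ and indices $i_j,i_{j+1}$. Apply \eqref{eq:local} to each of them. For $1<j<l$ we find that $x(\omega_j)$ and $x(\omega'_j)$ are within $R$ of the part of $\bx$ between $i_{j-1}$ and $i_{j+1}$, so they are at most $2M+2R$ apart. The two states are in the same $\Gamma_1$-orbit, hence equal by Lemma~\ref{lem:covers}(1). So the arrows form a chain. By \eqref{eq:local} and Lemma~\ref{lem:covers}(1) again, it is the only chain with these classes and indices. Its halfspaces are the $h_{i_j}$, so all the signs in the matrix product are positive.
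\end{proof}

Put $T_h=I+J_hK$. If the hyperplanes of $h$ and $h'$ coincide or cross, no arrow joins them, so $J_hKJ_{h'}=0$ by Lemma~\ref{lem:lift}(1). Therefore $T_h$ is unipotent, $T_{h^*}=T_h^{-1}$, and $T_h$ commutes with $T_{h'}$ when the hyperplanes cross.

For an edge path from $x$ to $y$ that enters successively the halfspaces $h_1,\dots,h_n$, let $T(x,y)=T_{h_1}\cdots T_{h_n}$. By these relations it does not depend on the path. Since $T(\gamma x,\gamma y)=\pi(\gamma)T(x,y)\pi(\gamma)^{-1}$, the formula
\[
\rho'(\gamma)=T(o,\gamma o)\pi(\gamma)
\]
defines a homomorphism into matrices over $\Z[q]$ of determinant $\pm1$. We set $\rho=\rho'\oplus\det\rho'$.

For real $q$, the singular values of $\rho_q(\gamma)$ are those of $T(o,\gamma o)$ together with an extra $1$. The matrix $T(o,\gamma o)$ has determinant $1$, so it satisfies $1/\sigma_1\le(\sigma_2/\sigma_1)^{1/2}\le1$. It thus suffices to prove the estimate \eqref{eq:A} and the singular value gap for $T(o,\gamma o)$.

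\subsection{Rerouting chains}
From now on $q\ge q_0$ is real, where $q_0=100+2N+(1+\#\Sigma)^{2N}$. Assume that $n=\dd(o,\gamma o)\ge N$. Choose integers $0=t_0<t_1<\dots<t_m=n$ with $N\le t_k-t_{k-1}\le2N$. The $k$-th \emph{block} is the set of indices $t_{k-1}<i\le t_k$. By Lemma~\ref{lem:lift}(2), at most $(1+\#\Sigma)^{2N}\le q$ chains have all their indices in a given block. Put
\[
\Delta_k=f(t_k)-f(t_{k-1}),
\]
so that $\Delta_k\ge N/\Lambda-C_0\ge U$. Choose a transverse index $p_k$ within $L$ of $(t_{k-1}+t_k)/2$, and call $\zeta_{p_k}$ the \emph{hub} of the block. A chain \emph{passes through the hub} if the hub is one of its states other than the first and the last.

\begin{lemma}\label{lem:reroute}
Let $\fc$ be a chain in the $k$-th block with $w(\fc)>\Delta_k-U$. There is a chain in this block with the same first and last states, which passes through the hub and has weight at least $w(\fc)-6D-2$.
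\end{lemma}

\begin{proof}
By \eqref{eq:upper} and \eqref{eq:local}, the chain $\fc$ has fewer than $U'$ slack arrows, it starts within $\Lambda U'+R$ of $x_{t_{k-1}}$, and it ends within $\Lambda U'+R$ of $x_{t_k}$. Each arrow has length at most $4L$, so by the choice of $N$ there are more than $2U'$ arrows. Let $\omega_j\to\omega_{j+1}$ be a tight arrow among the first $U'$, and let $\omega_{j'-1}\to\omega_{j'}$ be a tight arrow among the last $U'$. By \eqref{eq:local},
\[
b_{i_j}\le t_{k-1}+Q\qquad\text{and}\qquad a_{i_{j'}}\ge t_k-Q.
\]
Lemma~\ref{lem:loss}(4) gives arrows $\omega_j\to\zeta_t$ and $\zeta_{t'}\to\omega_{j'}$ with $i_j<t\le p_k-L$ and $p_k+L\le t'<i_{j'}$. Using Lemma~\ref{lem:loss}(3), replace the part of $\fc$ between $\omega_j$ and $\omega_{j'}$ by
\[
\omega_j\to\zeta_t\to\cdots\to\zeta_{p_k}\to\cdots\to\zeta_{t'}\to\omega_{j'}.
\]
The new part has loss at most $2(2D+1)$, and the old part has loss at least $-2D$. They have the same endpoints, so the weight drops by at most $6D+2$.
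\end{proof}

\subsection{The Anosov property and the norm estimate}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The finitely many $\gamma$ with $\dd(o,\gamma o)<N$ only affect the constants, because $T(o,\gamma o)$ has polynomial entries and norm at least $1$. For the other elements we apply Theorem~\ref{thm:framework} to multiples of the matrices $T_k=T(x_{t_{k-1}},x_{t_k})$.

Expanding the product and using Lemma~\ref{lem:lift}(2), we get
\[
T_k=I+\sum_iJ_{h_i}K+\sum_\fc Z(\fc)K,
\]
where $i$ and $\fc$ range over the indices and chains in the $k$-th block. Let $A_k$ be the sum of $Z(\fc)$ over those chains in the block that pass through the hub or have weight greater than $\Delta_k-U$. Let $\tilde r_k$ be the sum of $q^{w(\fc)}\one_{[\omega_1]}$ over the chains in the block that end at the hub. Let $\tilde c_k$ be the sum of $q^{w(\fc)}\one_{[\omega_l]}$ over those that start at the hub. Define
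\begin{align*}
B_k&=q^{-\Delta_k-3C_2}\,T_k,&r_k&=q^{f(t_{k-1})-f(p_k)-C_2}\,\tilde r_k,\\
P_k&=q^{-\Delta_k-3C_2}\,A_kK,&c_k&=q^{f(p_k)-f(t_k)-C_2}\,K^\top\tilde c_k,
\end{align*}
and let $E_k=B_k-P_k$ and $\eta=q^{-2C_2}$. We have $\norm K\le q^{C_0+1}$, so \eqref{eq:upper} gives $\norm{r_k}\le1$ and $\norm{c_k}\le1$. We now check the three conditions.

\medskip\noindent\textbf{(1) Comparison with a matrix of rank one.}
The matrix $\tilde r_k\tilde c_k^\top$ is the sum of $Z(\fc)$ over the chains in the block that pass through the hub. By Lemma~\ref{lem:reroute} and the bound on the number of chains,
\[
\tilde r_k\tilde c_k^\top\le A_k\le q^{6D+3}\,\tilde r_k\tilde c_k^\top.
\]
Multiplying on the right by $K\ge0$ gives $q^{-C_2}r_kc_k^\top\le P_k\le r_kc_k^\top$.

\medskip\noindent\textbf{(2) Overlap of consecutive blocks.}
Choose transverse indices $p_0\le L$ and $p_{m+1}\ge n-L$. For $0\le k\le m$, Lemma~\ref{lem:loss}(3) gives a chain $\fc_k$ of standard states from $\zeta_{p_k}$ to $\zeta_{p_{k+1}}$ with weight at least $f(p_{k+1})-f(p_k)$. Its steps are at most $4L$, while each hub is at least $49L$ away from the ends of its block.

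For $1\le k<m$, the chain $\fc_k$ therefore consists of a chain in block $k$, one arrow, and a chain in block $k+1$. So $\tilde c_k^\top K\tilde r_{k+1}\ge q^{f(p_{k+1})-f(p_k)}$, that is, $\langle c_k,r_{k+1}\rangle\ge\eta$.

The chain $\fc_0$ contributes to $\tilde r_1$. The chain $\fc_m$ contributes to $K^\top\tilde c_m$, with its last arrow providing the entry of $K$. By \eqref{eq:C0} we get $\norm{r_1},\norm{c_m}\ge q^{-C_0-C_2}\ge\eta$. So we may take $c_0=r_1/\norm{r_1}$ and $r_{m+1}=c_m/\norm{c_m}$.

\medskip\noindent\textbf{(3) The error.}
The chains omitted from $A_k$ have weight at most $\Delta_k-U$, and $\Delta_k\ge U$. Hence $\norm{T_k-A_kK}\le q^{\Delta_k-U+C_0+2}$, and $\norm{E_k}\le q^{-U}=\eta^7$.

\medskip
Theorem~\ref{thm:framework} now applies. Since $m\ge n/2N$, the ratio $\sigma_2/\sigma_1$ of $T(o,\gamma o)$ decays exponentially in $\dd(o,\gamma o)$ for each fixed $q$. So $\rho_q$ is projective Anosov. Writing $A=A_1KA_2K\cdots A_mK$, the theorem also gives
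\begin{equation}\label{eq:compare}
2^{-m}q^{-8C_2}\norm A\le\norm{T(o,\gamma o)}\le2^mq^{14C_2}\norm A.
\end{equation}

The concatenation of $\fc_0,\dots,\fc_m$ passes through every hub, so it contributes a term to $A$. Thus $\norm A\ge q^{f(n)-2C_0}$. Conversely, a non-zero term of $A_1K\cdots KA_m$ is given by a sequence of indices with gaps at most $4N=M$ and a sequence of classes as in Lemma~\ref{lem:lift}(2). Its exponent is therefore the weight of a chain along $\bx$, which is at most $f(n)+C_1$ by \eqref{eq:upper}. There are at most $(1+\#\Sigma)^n$ terms, so
\[
\norm A\le(1+\#\Sigma)^nq^{f(n)+C_1+C_0+1}.
\]
As $|f(n)-|\gamma|_S|\le D$ and $m\le n\le\Lambda|\gamma|_S$, these bounds and \eqref{eq:compare} prove \eqref{eq:A}, with $C$ independent of $q$. The assertion on degrees follows by dividing \eqref{eq:A} by $\log q$ and letting $q\to\infty$.
\end{proof}

\section{Density of scalar Cartan metrics}\label{sec:density}

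The first step below, the approximation by word metrics of large balls, is standard, compare \cite{OR}. We include it because our lengths need not be symmetric.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $C$ be the constant in \eqref{eq:length}, enlarged so that $\ell(s)\le C$ when $|s|=1$. For $n>3C$, the set $S=\{g:\ell(g)\le n\}$ is finite and generates $\Gamma$ as a semigroup. Let $\gamma\ne1$. By \eqref{eq:length} we have $\ell(\gamma)\le(n+C)|\gamma|_S$.

For the opposite bound, cut a geodesic word for $\gamma$ into pieces, taking each time the longest prefix of the remainder that lies in $S$. There are $l\ge|\gamma|_S$ pieces. Every piece but the last has $\ell>n-2C$, since appending one letter raises $\ell$ by at most $2C$. So \eqref{eq:length} gives $\ell(\gamma)\ge(l-1)(n-3C)-C$. Together,
\[
\bigl|\ell(\gamma)-n|\gamma|_S\bigr|\le3C|\gamma|_S+n.
\]
Apply Theorem~\ref{thm:A} to $S$, and put $c=n/\log q$. If $q$ is a large enough integer, there is $C'$ such that
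\[
\bigl|c\log\norm{\rho_q(\gamma)}-\ell(\gamma)\bigr|\le4C|\gamma|_S+C'\le\frac{4C}{n-3C}\,(\ell(\gamma)+n)+C'.
\]
It remains to choose $n$ with $4C/(n-3C)\le\ep$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Each $\ell_j$ is bounded above by an affine function of $\ell_0$. So for every $\ep>0$, Theorem~\ref{thm:B} gives lengths $\ell'_j=c_j\log\norm{\rho_j(\cdot)}$ with $|\ell'_j-\ell_j|\le\ep\ell_0+O(1)$. Let $\Theta'$ be the function associated to them.

Fix a compact set of vectors $\vv$ and $\ep'>0$, and let $s=\Theta(\vv)\pm\ep'$. The function $\Theta$ is finite and convex, so these values of $s$ are bounded. If $\ep$ is small enough, then $\sum_jv_j\ell'_j+s\ell'_0$ and $\sum_jv_j\ell_j+s\ell_0$ differ by at most $\frac{\ep'}2\ell_0+O(1)$. The series defining $\Theta'(\vv)$ thus converges at $\Theta(\vv)+\ep'$ and diverges at $\Theta(\vv)-\ep'$. Hence $|\Theta'-\Theta|\le\ep'$ on the compact set.
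\end{proof}

\section{Realization of growth indicators}\label{sec:growth}

Let $(\Lc,\psi)$ be as in Theorem~\ref{thm:D}. Being concave and homogeneous, $\psi$ is superadditive on $\Lc$.

\subsection{Steering words in a Schottky group}
Choose $u_1,\dots,u_r$ in the interior of $\fa^+$ that generate a cone whose interior contains $\Lc\setminus\{0\}$, and choose $v_0$ in the interior of $\Lc$. Let $a_i$ be a conjugate of $\exp(u_i)$. Let $y,z,b_1,\dots,b_p$ be conjugates of $\exp(v_0)$, where $p=\dim\G$.

The adjoint orbit of $v_0$ spans the Lie algebra of $\G$, because $v_0$ is regular and $\G$ has no compact factors. For generic conjugating elements, the logarithms of the $b_j$ therefore span the Lie algebra, and all the attracting and repelling flags are pairwise transverse. After scaling the $u_i$ and $v_0$ by a large integer, these elements freely generate a Borel Anosov group $\Delta$ satisfying \eqref{eq:additive}. We enlarge $C$ so that $\norm{\mu(a_i^n)-nu_i}\le C$ and $\norm{\mu(b_j^n)-nv_0}\le C$ for all $n\ge0$. We call $y$ and $z$ the \emph{binary letters}.

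\begin{lemma}\label{lem:steer}
There are $\varrho,C'>0$, and a constant $C_v$ for each $v\in\Lc$ with $\norm v\ge\varrho$, with the following property. For every string $\xi=\xi_1\cdots\xi_J$ of binary letters there is a word $g=\xi_1s_1\cdots\xi_Js_J$, where the $s_j$ are positive words in the $a_i$, such that
\begin{enumerate}
\item $\norm{\mu(g)-Jv}\le C'$;
\item every subword $g'$ with exactly $j$ binary letters satisfies $\norm{\mu(g')-jv}\le C_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C'=\sum_i\norm{u_i}+(2r+1)C$. We choose the $s_j$ inductively so that $g_j=\xi_1s_1\cdots\xi_js_j$ satisfies $\norm{\mu(g_j)-jv}\le C'$. The vector $jv-\mu(g_{j-1})-\mu(\xi_j)$ is within $C'+\norm{\mu(\xi_j)}$ of $v$. For $\varrho$ large it thus lies in the cone generated by the $u_i$. So it is within $\sum_i\norm{u_i}$ of $\sum_in_iu_i$ for some integers $n_i\ge0$. By \eqref{eq:additive}, the word $s_j=a_1^{n_1}\cdots a_r^{n_r}$ completes the induction step. This proves (1).

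The $n_i$ are bounded in terms of $v$, so (2) holds for prefixes. A subword is the difference of two prefixes, and (2) follows from \eqref{eq:additive}.
\end{proof}

\subsection{The subgroup}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
By upper semicontinuity, $\psi$ is bounded on unit vectors. Let $t$ be so small that $t\psi(v)=\frac12\log2$ implies $\norm v\ge\varrho$, and write $\psi$ for $t\psi$ from now on. Choose vectors $v_1,v_2,\ldots$ in the interior of $\Lc$ with $\psi(v_k)=\frac12\log2$, such that the directions of every tail of the sequence are dense in $\Lc$. Choose integers $m_k\ge k$ so large that, with $n_k=m_k^2$,
\begin{equation}\label{eq:mk}
\tfrac12m_kv_k+u\in\Lc\ \text{ whenever }\norm u\le C_{v_k}+C,\qquad2(n_k+1)2^{-m_k/4}\le2^{-k-1}.
\end{equation}
Choose also an integer $n_0$ such that $\frac12n_0v_0+u\in\Lc$ whenever $\norm u\le2C$, and $2p\,e^{-n_0\psi(v_0)/2}\le1/4$.

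For $k\ge1$ and $\xi\in\{y,z\}^{n_k}$, consider the string
\[
y^kz\cdot\xi\cdot y^{m_k}\cdot\xi\cdot zy^k,
\]
of length $J_k=2n_k+m_k+2k+2$. Let $g_{k,\xi}$ be the word that Lemma~\ref{lem:steer} associates to it for $v=v_k$. Let $\Gamma'<\Delta$ be generated by all the $g_{k,\xi}$ and by $b_1^{n_0},\dots,b_p^{n_0}$. This group is free and Borel transverse. The Zariski closure of $\langle b_j^{n_0}\rangle$ contains the one-parameter group $\exp(\R\log b_j)$, so $\Gamma'$ is Zariski dense.

\medskip\noindent\textbf{The upper bound.}
Two distinct strings above, one of which has level $k$, share a prefix or a suffix of length at most $k+1+n_k$. So in a reduced product $\gamma$ of $l$ generators and inverses, cancellation never reaches the middle $m_k$ binary letters of a factor $g_{k,\xi}^{\pm1}$. There is no cancellation next to a factor $b_j^{\pm n_0}$. The reduced word for $\gamma$ is thus the concatenation of the surviving parts of the $l$ factors. By \eqref{eq:additive}, we can write $\mu(\gamma)$ as a sum of $l$ vectors, each within $C$ of the Cartan projection of one surviving part.

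If a factor $g_{k,\xi}^{\pm1}$ loses $c$ binary letters at one end and $c'$ at the other, its vector is $(J_k-c-c')v_k+u$ with $\norm u\le C_{v_k}+C$, or the image of such a vector under $\iota$. Here $J_k-c-c'\ge m_k$. By \eqref{eq:mk} and superadditivity, the vector lies in $\Lc$, and on it
\[
e^{-\psi}\le2^{-(J_k-c-c'-m_k/2)/2}=2^{-n_k-k-1-m_k/4}\,2^{(c+c')/2}.
\]
The vector of a factor $b_j^{\pm n_0}$ also lies in $\Lc$, and on it $e^{-\psi}\le e^{-n_0\psi(v_0)/2}$. Hence $\mu(\gamma)\in\Lc$, and $e^{-\psi(\mu(\gamma))}$ is at most the product of these bounds. A junction at which $c$ binary letters cancel on each side contributes $2^c$ to this product. We charge it to the factor on its right.

Fix the preceding factor, if there is one, and fix the level $k$ and the sign of the next factor $g_{k,\xi}^{\pm1}$. If $c=k+1+j$ with $1\le j\le n_k$, then the first $j$ or the last $j$ letters of $\xi$ are determined, according to the sign. So the sum of $2^c$ over the allowed $\xi$ is at most
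\[
\sum_{j=0}^{n_k}2^{n_k-j}2^{k+1+j}=(n_k+1)2^{n_k+k+1}.
\]
The total contribution of all possible next factors is therefore at most
\[
\frac14+\sum_{k\ge1}2(n_k+1)2^{-m_k/4}\le\frac34.
\]
Summing over $l$, we obtain $\sum_{\gamma\in\Gamma'}e^{-\psi(\mu(\gamma))}\le4$.

Let $u\in\Lc$ be a unit vector and $\ep>0$. By upper semicontinuity there is an open cone $\Cc\ni u$ with $\psi(v)\le(\psi(u)+\ep)\norm v$ on $\Cc\cap\Lc$. So at most $4e^{(\psi(u)+\ep)T}$ elements satisfy $\mu(\gamma)\in\Cc$ and $\norm{\mu(\gamma)}\le T$. Thus $\psi_{\Gamma'}\le\psi$ on $\Lc$.

\medskip\noindent\textbf{The lower bound.}
Let $u$ be a unit vector in the interior of $\Lc$, and take $k\to\infty$ along a subsequence with $v_k/\norm{v_k}\to u$. The $2^{n_k}$ elements $g_{k,\xi}$ have Cartan projections within $C'$ of $J_kv_k$. Since $J_k/n_k\to2$ and $\psi$ is continuous at $u$,
\[
\frac{n_k\log2}{J_k\norm{v_k}+C'}=\frac{2n_k\,\psi(v_k)}{J_k\norm{v_k}+C'}\longrightarrow\psi(u).
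\]
So $u$ lies in the limit cone and $\psi_{\Gamma'}(u)\ge\psi(u)$. As $\mu(\Gamma')\subset\Lc$, the limit cone is $\Lc$. Finally, for $u$ in the boundary of $\Lc$, upper semicontinuity of $\psi_{\Gamma'}$ and superadditivity of $\psi$ give
\[
\psi_{\Gamma'}(u)\ge\limsup_{s\to0^+}\psi(u+sv_0)\ge\psi(u).
\]
Hence $\psi_{\Gamma'}=\psi$ on all of $\Lc$.
\end{proof}

\end{document}
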